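# Every anyon with infinite braid group image is universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an object of a unitary braided fusion category. We prove that either all braid group images of $X$ are finite, or their closures contain all unitary gates on encoded qubits, without leakage. In the second case, for simple $X$, pair creation, braiding and pair fusion suffice to solve every problem in BQP. With a theorem of Li and Ruan, this proves that every anyon whose squared dimension is not an integer is braiding universal, as conjectured by Rowell.

## 1. Introduction

Let $X$ be a nonzero object of a unitary braided fusion category. A simple object is called an *anyon*. The braiding gives unitary representations $B_n\to \mathrm{End}(X^{\otimes n})$; let $\mathcal G_n$ be the closure of the image. One says that $X$ has *property F* if every $\mathcal G_n$ is finite.

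Naidu and Rowell [NR] conjectured that an anyon has property F exactly when $d(X)^2\in\mathbb Z$. Rowell [R1, Conjecture 3.1] states a stronger conjecture:

> An anyon $X$ is braiding universal if and only if $d(X)^2\notin\mathbb Z$.

**Previous results.** Universality has been proved family by family. Freedman, Larsen and Wang [FLW] treated the Jones and Jones–Wenzl representations, and Larsen, Rowell and Wang [LRW] treated the BMW representations. These proofs need a braid generator with very few eigenvalues and a knowledge of the irreducible constituents; see the survey [RW]. For exceptional quantum groups, Rowell [R2] proved that the images are infinite. The best general result I know is the following (see also [P]).

**Theorem (Li–Ruan [LR, Corollary 1.2]).** *If a simple object $X$ of a pseudo-unitary braided fusion category has property F, then $\mathrm{FPdim}(X)^2\in\mathbb Z$.*

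This gives an infinite image, but not universality: the closures could a priori be virtually abelian, or of polynomial dimension as for free fermions. We show that there are no such intermediate cases.

**Theorem A.** *Suppose $X$ does not have property F. Then there are $m\ge1$ and isometries*
$$\iota_N:(\mathbb C^2)^{\otimes N}\to \mathrm{Hom}(\mathbf 1,X^{\otimes mN})\qquad(N\ge2)$$
*with the following property. For every $U\in U(4)$ there is $g\in\mathcal G_{2m}$ such that*
$$\big(1^{\otimes m(i-1)}\otimes g\otimes 1^{\otimes m(N-i-1)}\big)\,\iota_N=\iota_N\,U_{i,i+1}\qquad(1\le i<N).$$
*A circuit of $L$ such gates is simulated, up to a phase and an error $\varepsilon$, by a braid of length $O(L\log^{c}(L/\varepsilon))$. If the category generated by $X$ has no nontrivial transparent boson, one can take $\iota_N=\iota^{\otimes N}$.*

In particular, either all $\mathcal G_n$ are finite or $\dim\mathcal G_{mN}\ge4^N$ for all $N\geq 2$.

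No special initial state is needed for computation. An *experiment* consists of creating pairs $X,\bar X$ from the vacuum, braiding, and finally testing whether certain disjoint neighbouring pairs fuse to the vacuum.

**Theorem B.** *Let $X$ be an anyon without property F. Every problem in BQP can be solved in polynomial time, with bounded error, by a classical computer that runs experiments.*

**Corollary C.** *If $X$ is an anyon with $d(X)^2\notin\mathbb Z$, then $X$ is braiding universal in the sense of both theorems.*

The corollary follows at once from the Li–Ruan theorem, which is used nowhere else. It settles the "if" direction of Rowell's conjecture. I do not prove the "only if" direction. By Theorem A it is now equivalent to the remaining half of the property F conjecture for unitary categories, which is known in the weakly group-theoretical case [GN].

Some encoding is unavoidable. If $\tau$ is the Fibonacci anyon, braids act on the fusion spaces of $\tau\boxtimes\tau$ by operators $g\otimes g$, and these are not projectively dense.

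**Method.** A precedent for using Lie theory is Stoimenow's proof [S] that the Lawrence–Krammer representation is dense. He uses unitarity to regard the closed image as a compact Lie group, and controls its identity component through the subgroups $B_k\subset B_n$ and their full twists. He then passes to links by viewing the trace of a larger braid as a linear function of the matrix of a smaller one.

We too regard the closed image as a compact Lie group, but where he uses Dynkin's classification we study the Lie algebras for all colourings at once. Other borrowed ideas are group averaging of Hamiltonians [Z], the determinant argument behind Vafa's theorem [E], Barrington's commutator trick [B], and algorithmic cooling [SV].

## 2. Preliminaries

Let $\mathcal C$ be the fusion subcategory generated by $X$, taken to be strict. Every simple object of $\mathcal C$ embeds in a positive tensor power of $X$. Our general reference is [EGNO].

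We write $\beta_{x,y}$ for the braiding, $M_{x,y}=\beta_{y,x}\beta_{x,y}$ for the monodromy, $\theta$ for the twist, and $\cup_y:\mathbf 1\to\bar y\otimes y$ for the standard cup. The trace $\mathrm{tr}$ and the left partial trace $\mathrm{tr}_a$ are normalized to be unital, and $\|T\|_2^2=\mathrm{tr}(T^*T)$. A simple object $c$ is *transparent* if $M_{c,x}=1$ for all $x$, and a *transparent boson* if also $\theta_c=1$.

For simple objects put $p(c|a,b)=N_{ab}^c\,d_c/(d_ad_b)$. In any fusion category, with Frobenius–Perron dimensions,
$$\sum_a d_a^2\,p(c|a,b)=d_c^2=\sum_b d_b^2\,p(c|a,b).\tag{1}$$

A *character* is a function $\chi(a)=\phi(a)/d_a$ on simple objects, where $\phi$ is a ring homomorphism from the Grothendieck ring to $\mathbb C$. The characters form a basis of the functions on simple objects. They satisfy $\chi(\mathbf 1)=1$, $|\chi|\le1$, $\chi(\bar a)=\overline{\chi(a)}$, and
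$$\sum_c p(c|a,b)\chi(c)=\chi(a)\chi(b).\tag{2}$$
Let $\chi_x\in\mathrm{End}(x)$ act by $\chi(a)$ on the $a$-isotypic part of $x$.

### De-equivariantization

We use the following standard facts [DGNO, §4; M]. Let $\mathrm{Rep}\,G\subset\mathcal C$ be the maximal Tannakian subcategory of a symmetric fusion subcategory $\mathcal E$.

**(D1)** The category $\mathcal C$ is the equivariantization of a braided $G$-crossed fusion category $\mathcal C_G$. The forgetful functor $F$ is faithful and dominant. The image $F(\mathcal E)$ generates a copy of $\mathrm{Vec}$ or $\mathrm{sVec}$ in the trivial component. Every morphism $Fy\to Fy'$ has the form $(\epsilon\otimes1)F(\alpha)$, where $\alpha:y\to A\otimes y'$, $A\in\mathrm{Rep}\,G$ is the regular algebra, and $\epsilon:FA\to\mathbf 1$.

**(D2)** If $\mathcal E$ is the Müger centre, then $\mathcal C_G$ is unitary and braided, it has no nontrivial transparent boson, and $F$ is unitary and braided. Each $\mathrm{Hom}(\mathbf 1,Fy)$ is a unitary $G$-module with invariants $\mathrm{Hom}(\mathbf 1,y)$. These actions are compatible with tensor products and with morphisms of $\mathcal C$.

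**In §§3–6 we assume that $\mathcal C$ has no nontrivial transparent boson.** We remove this assumption in §7.

### The Lie algebras

A *word* is a list $w=(x_1,\dots,x_n)$ of objects. Put $|w|=x_1\otimes\dots\otimes x_n$ and $V(w)=\mathrm{Hom}(\mathbf 1,|w|)$. Then $V(w)\otimes V(w')\subset V(ww')$. By naturality, braiding a vector of $V(w)$ as a block past other strands does not change it.

The natural endomorphisms of the functor $(x_1,\dots,x_n)\mapsto x_1\otimes\dots\otimes x_n$ form a finite-dimensional $C^*$-algebra. Let $\Gamma_n$ be the closure of the image of the pure braid group $P_n$ in this algebra, and let $\mathfrak g_n$ be its complexified Lie algebra. We write $Z(w)$, $\Gamma(w)$ and $\mathfrak g(w)$ for evaluations on a word.

The family $\mathfrak g=(\mathfrak g_n)$ is closed under adjoints. It is also closed under:

- cabling, which substitutes $x\otimes y$ for one argument;
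- deleting a strand, which substitutes $\mathbf 1$;
- adding an idle strand at either end;
- conjugating by any braid.

Indeed, each of these operations is a $*$-homomorphism that takes pure braids to pure braids.

## 3. Removing leakage

We first construct a state that detects every non-transparent charge. Let $R$ be the sum of all simple objects, one from each class. For $1\le i\le r$, let $M_i(x)\in\mathrm{End}(x\otimes R^{\otimes r})$ be the pure braid that carries $x$ around the $i$-th copy of $R$:
$$M_i(x)=(\beta_{Y,x}\otimes1)(1_Y\otimes M_{x,R}\otimes1)(\beta_{Y,x}^{-1}\otimes1),\qquad Y=R^{\otimes(i-1)}.$$
Let $\Pi_x$ be the projection onto the common fixed part of the $M_i(x)$.

**Lemma 1.** *For large $r$ there is a unit vector $\eta\in\mathrm{Hom}(\mathbf 1,R^{\otimes r})$ such that $\Pi_c(1_c\otimes\eta)=0$ for every non-transparent simple $c$.*

*Proof.* The right partial trace of $M_{c,R}$ is a scalar $s$. Since $M_{c,R}$ is a unitary different from $1$, we have $s\ne1$. Tracing out the last strand involved shows that the operators $M_i(c)-s$ are pairwise orthogonal, with squared 2-norm $1-|s|^2$. So their mean $T$ has $\|T\|_2^2\le1/r$. Since $T\Pi_c=(1-s)\Pi_c$,
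$$\mathrm{tr}\,\Pi_c\le \frac1{r|1-s|^2}.$$

The linear map $\eta\mapsto\Pi_c(1_c\otimes\eta)$ takes values in $\mathrm{Hom}(c,\mathrm{im}\,\Pi_c)$. This space has dimension at most $d(\mathrm{im}\,\Pi_c)=O(d_R^r/r)$.

On the other hand, $\dim\mathrm{Hom}(\mathbf 1,R^{\otimes r})$ is the number of simple summands of $R^{\otimes(r-1)}$, which is at least $d_R^{r-2}$. For large $r$ the finitely many maps therefore have a nonzero common kernel. ∎

**Definition.** An operator $A$ on $V(w_1)\otimes\dots\otimes V(w_N)$ is *available* if there are a word $b$, a unit vector $\varphi\in V(b)$ and $Z\in\mathfrak g(w_1\cdots w_Nb)$ such that
$$Z(v\otimes\varphi)=Av\otimes\varphi,\qquad Z^*(v\otimes\varphi)=A^*v\otimes\varphi$$
for all $v\in V(w_1)\otimes\dots\otimes V(w_N)$. We call $\varphi$ a *catalyst* and the $w_i$ *blocks*. Let $\mathfrak a(w_1|\cdots|w_N)$ be the set of available operators.

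Elements of $\mathfrak g(w)$ are available on $V(w)$, with $b$ empty.

**Lemma 2.**

1. *The set $\mathfrak a(w_1|\cdots|w_N)$ is a $*$-closed complex Lie algebra, and one catalyst serves all its elements. Availability is preserved by permuting blocks, by tensoring with the identity of a new block, and by conjugating within a block by a braid or by an element of $\Gamma(w_i)$.*
2. *If $A\otimes K$ is available, where $K\neq0$ is a normal operator on the last block, then $A$ is available.*
3. *If $A\in\mathfrak a(ww'|w_2|\cdots|w_N)$, then its compression to $V(w)\otimes V(w')\otimes V(w_2)\otimes\cdots$ lies in $\mathfrak a(w|w'|w_2|\cdots|w_N)$.*

*Proof.* (1) Blocks and catalysts can be moved freely by braids. So the tensor product of finitely many catalysts serves each of the corresponding operators. The claims now follow from the closure properties of $\mathfrak g$.

(2) Add to the catalyst an eigenvector of $K$ with nonzero eigenvalue. It is also an eigenvector of $K^*$.

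(3) Let $Z$ implement $A$, and write its word as $ww''$. Insert $r$ idle strands coloured $R$ between $w$ and $w''$, by adding them at the end and conjugating with a block braiding. The resulting $\tilde Z\in\mathfrak g$ satisfies
$$\tilde Z(1\otimes\eta\otimes1)=(1\otimes\eta\otimes1)Z.$$

Let $\mathcal K$ be the compact group generated by $\theta_{|w|}\otimes1$ and the $M_i(|w|)\otimes1$. It normalizes $\mathfrak g$. Indeed, the $M_i(|w|)$ are pure braids, and $\theta_{|w|}$ is a full twist times the twists of the letters, which commute with natural endomorphisms. Hence
$$\bar Z=\int_{\mathcal K}h\tilde Zh^{-1}\,dh\in\mathfrak g .$$

For $v\in V(w)$ and $v''\in V(w'')$, the group $\mathcal K$ fixes $v\otimes\eta\otimes v''$. With $\Pi=\int_{\mathcal K}h\,dh$ we get
$$\bar Z(v\otimes\eta\otimes v'')=\Pi\,(1\otimes\eta\otimes1)\,Z(v\otimes v'').$$

Decompose $|w|$ into simple objects $c$. If $c\ne\mathbf 1$, then $\theta_c\ne1$ or $c$ is non-transparent. In either case $\Pi(1\otimes\eta\otimes1)$ kills that summand, by Lemma 1 in the second case. On the summands $c=\mathbf 1$, $\Pi$ is the identity.

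So $\bar Z$ acts as $Z$ followed by the projection onto $V(w)\otimes V(w'')$, and it leaves $\eta$ unchanged. The construction commutes with adjoints. Add $\eta$ to the catalyst. ∎

## 4. Active characters

For $Z\in\mathfrak g_{n+1}$ and a word $w$ of length $n$, expand in characters:
$$\mathrm{tr}_a\,Z(a,w)=\sum_\chi\chi(a)K_\chi,\qquad K_\chi\in\mathrm{End}(|w|).\tag{3}$$
Call $\chi$ *active* if $K_\chi\ne0$ for some $Z$ and $w$.

**Lemma 3.** *Let $\chi$ be active, and let $w_1,\dots,w_N$ be words. Let $W_i$ be the operator on $V(w_i)$ given by $\chi_x$, where $x$ is the product of an initial or final segment of $w_i$, possibly empty. Then $W_1\otimes\dots\otimes W_N$ is available.*

*Proof.* After braiding within blocks, we may assume that all the segments are final. Write $|w_i|=y_i\otimes x_i$. For any character $\psi$, let $W_i^\psi$ be the action of $\psi_{x_i}$ on $V(w_i)$.

Choose $Z$ and $w$ with $K_\chi\ne0$. Let $b=w\bar w$, where $\bar w$ is the dual word. The algebra $\mathrm{End}(|w|)$ acts faithfully on $V(b)$.

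By moving blocks, nest them in the order $y_N\cdots y_1x_1\cdots x_N\,w\bar w$. Apply the cabled element $Z(x_1\otimes\dots\otimes x_N,w)$, and compress it to $V(w_1)\otimes\dots\otimes V(w_N)\otimes V(b)$.

The space $V(w_i)$ has an orthonormal basis consisting of normalized cups $\cup_{a_i}$, with $a_i$ simple, followed by isometries $\bar a_i\to y_i$ and $a_i\to x_i$. By naturality the compression is diagonal in the product basis. Its entry is the partial trace of $Z(a_1\otimes\dots\otimes a_N,w)$ over $a_1\otimes\dots\otimes a_N$. By (2) and (3), this entry is $\sum_\psi\psi(a_1)\cdots\psi(a_N)K_\psi$. So by Lemma 2(3), the operator
$$\sum_\psi W_1^\psi\otimes\dots\otimes W_N^\psi\otimes K_\psi$$
is available.

Apply this with one more block $(\bar a,a)$. Its space is one-dimensional, so we may absorb it into the catalyst. The effect is to multiply the term of $\psi$ by $\psi(a)$. The matrix $(\psi(a))$ is invertible, so each term is available separately.

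Thus $W\otimes K_\chi$ is available, where $W=W_1\otimes\dots\otimes W_N$. The case $N=0$ shows that $K_\chi$ is available, and hence so is $K_\chi^*$. If $K_\chi$ is normal, apply Lemma 2(2). Otherwise apply it to
$$[W\otimes K_\chi,\,1\otimes K_\chi^*]=W\otimes[K_\chi,K_\chi^*].\qquad∎$$

Let $\mathcal C_0$ consist of the sums of simple objects $a$ such that $\chi(a)=1$ for every active $\chi$. By (2) and $|\chi|\le1$, it is a fusion subcategory. The Lie algebras do not see it:

**Lemma 4.** *For $a\in\mathcal C_0$ and $Z\in\mathfrak g$, we have $Z(a\otimes y,w)=1_a\otimes Z(y,w)$.*

*Proof.* We may take $a$ and $y$ simple. By (3), $\mathrm{tr}_aZ'(a,w')=Z'(\mathbf 1,w')$ for every $Z'\in\mathfrak g$. Applied to a cabling of $Z$, this gives $\mathrm{tr}_aZ(a\otimes y,w)=Z(y,w)$.

The map $T\mapsto1_a\otimes\mathrm{tr}_aT$ is an orthogonal projection. So with $\nu(y)=\|Z(y,w)\|_2^2$,
$$\|Z(a\otimes y,w)-1_a\otimes Z(y,w)\|_2^2=\sum_cp(c|a,y)\nu(c)-\nu(y).$$
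Multiply by $d_y^2$ and sum over $y$. By (1) the right side sums to zero, so every left side vanishes. ∎

## 5. A finiteness criterion

For $Z\in\mathfrak g$ put
$$\zeta=(1_{\bar y}\otimes Z(y,w))(\cup_y\otimes1):\ |w|\to\bar y\otimes y\otimes|w|.$$
Call a simple object $c$ *exchanged* if $\zeta_f=(f\otimes1)\zeta\ne0$ for some $Z,y,w$ and some $f:\bar y\otimes y\to c$.

**Proposition 5.** *If every exchanged object lies in $\mathcal C_0$, then every $\Gamma_n$ is finite.*

*Proof.* Let $\mathcal E$ be the Müger centre of $\mathcal C_0$.

**Step 1: exchanged objects lie in $\mathcal E$.** Regard $a$ as a variable, and put
$$M=M_{a,\bar y\otimes y}\otimes1,\qquad Z_1=1_a\otimes1_{\bar y}\otimes Z(y,w).$$
The element $MZ_1M^{-1}-Z_1$ belongs to $\mathfrak g$ and vanishes at $a=\mathbf 1$. By Lemma 4 it vanishes for all $a\in\mathcal C_0$.

Since $M$ fixes $1_a\otimes\cup_y\otimes1$, it follows that $M$ fixes $1_a\otimes\zeta$ for such $a$. Therefore
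$$\big((M_{a,c}-1)\otimes1\big)(1_a\otimes\zeta_f)=0.$$
Bending the output $|w|$ turns $\zeta_f\neq0$ into a split epimorphism $|w|\otimes\overline{|w|}\to c$. Hence $M_{a,c}=1$.

**Step 2: the first strand.** Apply (D1) to $\mathcal E$, and put $\mathcal F=\mathcal C_G$. For simple $u\in\mathcal F$, let $y_u$ be the $u$-isotypic component of $Fy$. Put $Y=F|w|$. We claim that $FZ(y,w)$ preserves $y_u\otimes Y$ and acts there as $1\otimes Z_0$ for some $Z_0$.

The algebra $A$ of (D1) lies in $\mathcal C_0$. So Lemma 4 and the description of morphisms in (D1) show that $FZ(y,w)$ is natural for *all* morphisms $Fy\to Fy'$ of $\mathcal F$. In particular, for each simple summand $u$ of $Fy$, it restricts to an operator $Z_u$ on $u\otimes Y$. This operator is the same for all copies of $u$.

The only possible simple constituents of $F(\mathcal E)$ are $\mathbf 1$ and an invertible object $\delta$ of trivial degree with $\beta_{\delta,\delta}=-1$. Each occurs at most once in $\bar u\otimes u$. By Step 1,
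$$Z_u=1_u\otimes Z_0+(\mu\otimes1)(1_u\otimes\kappa),$$
where $\mu:u\otimes\delta\to u$ is an isomorphism and $\kappa:Y\to\delta\otimes Y$. The second term is absent if there is no such $\mu$.

Suppose $\mu$ exists, and put $\mu'=\mu\beta_{\delta,u}$. Naturality and the hexagon identity give
$$\mu'(1_\delta\otimes\mu)=\mu(\mu\otimes1_\delta)\beta_{\delta,u\otimes\delta}=-\mu(\mu'\otimes1_\delta).$$
On the other hand, $\delta$ is a summand of $Fa$ for some $a\in\mathcal E$. So Lemma 4 and naturality in $\mathcal F$ give $Z_u(\mu'\otimes1)=(\mu'\otimes1)(1_\delta\otimes Z_u)$. The terms with $Z_0$ cancel, leaving
$$\big(\mu(\mu'\otimes1_\delta)\otimes1\big)(1\otimes1\otimes\kappa)=\big(\mu'(1_\delta\otimes\mu)\otimes1\big)(1\otimes1\otimes\kappa).$$
The two displayed identities force $\kappa=0$. This proves the claim.

**Step 3: all strands.** For $y\in\mathcal C$ and $z\in\mathcal F$, the crossed braiding and the equivariant structure give isomorphisms
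$$h_{z,y}:z\otimes Fy\to Fy\otimes z.$$
They are natural in $z$ and satisfy
$$h_{z\otimes z',y}=(h_{z,y}\otimes1)(1\otimes h_{z',y}),\qquad h_{Fy',y}=F\beta_{y',y}.$$
If $z$ has degree $g$, then $h_{z,y}$ maps $z\otimes y_u$ onto $y_{gu}\otimes z$. Consequently braids permute the *components* $(y_1)_{u_1}\otimes\dots\otimes(y_n)_{u_n}$.

We claim that $FZ(y_1,\dots,y_n)$ is a scalar on each component. Let $Z^{(i)}\in\mathfrak g$ be the conjugate of $Z$ by
$$\beta_{y_i\otimes\dots\otimes y_n,\;y_1\otimes\dots\otimes y_{i-1}},$$
so that $y_i$ is the first strand of $Z^{(i)}$. After applying $F$, this braiding is natural for all $\mathcal F$-morphisms of the strands $i,\dots,n$. So Step 2 for $Z^{(i)}$ shows that $FZ$ commutes with the isotypic projections of strand $i$. Thus $FZ$ preserves every component.

Suppose inductively that on a component $FZ=1\otimes T$, with $T$ acting on the strands $i,\dots,n$. On the corresponding component we then have $FZ^{(i)}=T\otimes1$. By Step 2 this operator is the identity on its first factor. A partial trace over the trailing factors gives $T=1\otimes T'$. The claim follows by induction.

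**Step 4: determinants.** Fix a group homomorphism $v:\mathbb C^\times\to\mathbb R$, not necessarily continuous. Choose bases of the spaces $\mathrm{Hom}(s,x\otimes t)$, for objects $x\in\mathcal F$ and simple $s,t$. For a word $x_1,\dots,x_n$, composition then gives a product basis of $\mathrm{Hom}(s,x_1\otimes\dots\otimes x_n\otimes t)$.

Let $\phi$ be an isomorphism between the products of two words, both of dimension $d>0$. Put $\Delta=\sum_sd_s^2$ and
$$\ell(\phi)=\frac1{d\Delta}\sum_{s,t}d_sd_t\;v\big(\det\mathrm{Hom}(s,\phi\otimes1_t)\big).$$
The ordering of the bases is irrelevant, because $v(-1)=0$. We have
$$\ell(\phi\phi')=\ell(\phi)+\ell(\phi'),\qquad\ell(\lambda\cdot1)=v(\lambda),\qquad\ell(1\otimes\phi)=\ell(\phi)=\ell(\phi\otimes1).$$
The first identity is clear. The others follow by decomposing into blocks and using $\sum_sd_sN_{xt}^s=d_xd_t$ and $\sum_td_tN_{xt}^s=d_xd_s$.

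Fix $y$. For a nonzero object $z$ of degree $g$, and $u$ with $y_u\ne0$, put
$$r(z,u)=\ell\big(h_{z,y}:z\otimes y_u\to y_{gu}\otimes z\big).$$
By naturality, $r(z,u)$ depends on $z$ only through its isomorphism class, not through its bases or its presentation as a word. Using adapted bases, we see that $d_z\,r(z,u)$ is additive for direct sums in a fixed degree. For $z'$ of degree $g'$, the formula for $h_{z\otimes z',y}$ gives
$$r(z\otimes z',u)=r(z,g'u)+r(z',u).$$

Average this over simple $z$ with weights $d_z^2/\Delta$. Put $\Phi_y(u)=\Delta^{-1}\sum_zd_z^2\,r(z,u)$. By (1) we obtain
$$r(z',u)=\Phi_y(u)-\Phi_y(g'u).$$
So the value of $\ell$ on a crossing is the decrease of $\sum_i\Phi_{y_i}(u_i)$. It follows that $\ell$ vanishes on the restriction of a pure braid to any component that it preserves.

Now let $P\subset P_n$ be the preimage of the identity component $\Gamma_n^0$. By Step 3, each element of $P$ acts on each component by a scalar $\lambda$. We have shown that $v(\lambda)=0$ for every $v$, so $\lambda$ is a root of unity.

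The group $P$ has finite index in $P_n$, so it is finitely generated. Its image is abelian and torsion, hence finite. Therefore $\Gamma_n$ is finite. ∎

## 6. An algebra of available operators

**Proposition 6.** *Suppose $X$ does not have property F. Then there are a word $w$ in $X$ and $\bar X$, a unit vector $\Omega\in H=V(w)$ made of nested cups, and a unital $*$-algebra $\mathcal A\subset\mathrm{End}(H)$ such that:*

1. *the state $\omega=\langle\Omega,\cdot\,\Omega\rangle$ on $\mathcal A$ is not a trace; in particular $\mathcal A$ is noncommutative;*
2. *for every $N\geq1$, every element of $\mathcal A^{\otimes N}$ is available on $H^{\otimes N}$.*

*Proof.* By Proposition 5 there are an active character $\chi$ and an exchanged object $c$ with $\chi(c)\ne1$. By naturality, the objects witnessing the exchange may be taken simple, and then replaced by powers of $X$. After cabling, $c$ is exchanged by an element $Z$ acting on $X^{\otimes k}\otimes X^{\otimes l}$, with $y=X^{\otimes k}$.

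Let $w=\bar X^kX^kX^l\bar X^l$, and let $\Omega$ be the normalized product of the two nested cups. Let $W$ be $\chi$ applied to the first $2k$ strands. Extending $Z$ by idle strands, we have
$$W\Omega=\Omega,\qquad WZ\Omega\ne Z\Omega.\tag{4}$$

Let $\mathcal J$ be the span of $1$ and the $\Gamma(w)$-conjugates of $W$ and $W^*$. Let $\mathcal A$ be the algebra generated by $\mathcal J$.

(1) Suppose $\omega$ is a trace. Then its support projection $e$ is central in $\mathcal A$, and $\omega$ is faithful on $e\mathcal A$. Since $W\Omega=\Omega$, we get $(W-1)e=0$.

The connected group $\Gamma(w)^0$ normalizes $\mathcal A$, so it fixes $e$. Hence for $g\in\Gamma(w)^0$ we have $eg\Omega=g\Omega$, and so $Wg\Omega=g\Omega$. Differentiating contradicts (4).

(2) By Lemmas 3 and 2(1), every element of $\mathcal J^{\otimes N}$ is available. Let $\mathcal M$ be the space of operators $B$ on $H^{\otimes N}$ such that $B\otimes J$ is available for all $j\ge0$ and all $J\in\mathcal J^{\otimes j}$. It contains $\mathcal J^{\otimes N}$. It is closed under brackets, because
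$$[B\otimes J,\,B'\otimes1]=[B,B']\otimes J.$$

By (1) there are Hermitian $A,A'\in\mathcal J$ with $[A,A']\ne0$. For $B\in\mathcal M$, the operator
$$[B\otimes J\otimes A,\;B\otimes1\otimes A']=B^2\otimes J\otimes[A,A']$$
is available. Lemma 2(2) gives $B^2\in\mathcal M$.

A linear space closed under squares and brackets is an associative algebra. Hence $\mathcal M\supset\mathcal A^{\otimes N}$. ∎

## 7. Proof of Theorem A

**Without transparent bosons.** Choose a $*$-subalgebra $M_2(\mathbb C)\subset\mathcal A$, not necessarily unital, and a plane $Q\subset H$ on which it acts in the standard way. Let $\varphi\in V(b)$ be a catalyst for all of $\mathcal A\otimes\mathcal A$.

If $Z$ implements a skew-Hermitian $A$, then so does $(Z-Z^*)/2$, which lies in the real Lie algebra of $\Gamma(wwb)$. Exponentiating gives:

> $(*)$ Every unitary of $\mathcal A\otimes\mathcal A$ is realized on $H\otimes H\otimes\varphi$ by an element of $\Gamma(wwb)^0$.

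Insert an idle second copy of $\varphi$. Then every unitary of $(Q\otimes\varphi)^{\otimes2}$ is realized by an element of $\Gamma(wbwb)^0$.

Choose morphisms from the letters of $wb$ to powers of $X$ whose tensor product $f$ is nonzero on $Q\otimes\varphi$. By naturality, $f\otimes f$ intertwines pure braids with their cablings. By Schur's lemma it is a multiple of an isometry on $(Q\otimes\varphi)^{\otimes2}$. So a multiple of $f$ gives an isometry $\iota:\mathbb C^2\to\mathrm{Hom}(\mathbf 1,X^{\otimes m})$, and $\iota_N=\iota^{\otimes N}$ has the required property.

**In general.** Use (D2). The object $FX$ generates $\mathcal C_G$ and has the same groups $\mathcal G_n$. So we obtain an encoding $\iota$ into the $G$-module $E=\mathrm{Hom}(\mathbf 1,FX^{\otimes m})$. Let $q=\iota|0\rangle$.

The dual of $E$ embeds in a tensor power of $E$. Indeed, $E^*\cong\Lambda^{\dim E-1}E\otimes(\det E)^{-1}$, and $\det E$ has finite order. So there is a unit vector $\bar q\in\mathrm{Hom}(\mathbf 1,FX^{\otimes m'})$, for some $m'$, such that $\langle\bar q,g\bar q\rangle=\overline{\langle q,gq\rangle}$ for all $g\in G$. Replace $\iota$ by $\iota\otimes\bar q$, treating the new strands as idle.

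Let $\Pi_G$ be the projection onto $G$-invariants. It commutes with braids, and
$$\|\Pi_G(q\otimes\bar q)^{\otimes N}\|^2=\frac1{|G|}\sum_g|\langle q,gq\rangle|^{2N}>0.$$
So $\Pi_G\,\iota^{\otimes N}$ is a nonzero intertwiner for all the gates, with values in a fusion space of $\mathcal C$. By Schur's lemma, a multiple of it is an isometry $\iota_N$.

**Efficiency.** We use the Solovay–Kitaev theorem in the form of [K, Theorem 2.4]. If a finite symmetric set generates a dense subgroup of a compact connected semisimple Lie group, then every element is approximated within $\varepsilon$ by an efficiently computable word of length $O(\log^c(1/\varepsilon))$.

Each $U\in SU(4)$ is a commutator, so it lifts to the semisimple group $[\mathcal G_{2m}^0,\mathcal G_{2m}^0]$. Braids are dense in this group. Finitely many of them generate a dense subgroup, since the topologically generating pairs form a nonempty open set. Approximate each lift within $\varepsilon/L$ in operator norm; the errors add. ∎

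The fixed data here and below can be taken algebraic, hence computable. By Ocneanu rigidity and the Tarski–Seidenberg theorem, the category has a unitary presentation with algebraic entries. The compact groups are then algebraic over the real algebraic numbers, and our finitely many choices are subject to semialgebraic conditions.

## 8. Proof of Theorem B

It suffices to estimate $|\langle0^N|U|0^N\rangle|^2$ to a small constant accuracy, for a given quantum circuit $U$. The functor $F$ of (D2) preserves cups, caps, braids and traces, so we may compute in $\mathcal C_G$.

Take $w,\Omega,\mathcal A,Q,\varphi$ as above. By applying morphisms to its letters, as in §7, we may assume that $b$ is a word in $X$. Let $q_0,q_1$ be an orthonormal basis of $Q$. We first compute with many data blocks in the state $\Omega$ and a single auxiliary state $\psi=q_0\otimes\varphi$. We then eliminate $\psi$.

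**Step 1: gates on logarithmically many blocks.** Embed $SU(2)$ in the unitary group of $\mathcal A$ through $M_2(\mathbb C)$, extending by the identity, and let it act on the auxiliary block. For a projection $P$ on data blocks, put
$$C_P(g)=P\otimes g+(1-P)\otimes1.$$

Fix a basis of $\mathcal A$ consisting of projections. Let $I\subset SU(2)$ be a binary icosahedral group containing the standard quaternion group. Our finite gate set consists of the $C_P(g)$, with $P$ in the basis and $g\in I$, together with generators of a dense subgroup of $SU(2)$.

These gates are commutators of unitaries of $\mathcal A\otimes\mathcal A$. By $(*)$ and Solovay–Kitaev, they are efficiently approximated by braids, after moving the relevant blocks together.

For $P$ and $P'$ on disjoint sets of blocks, group commutators satisfy
$$[C_P(g),C_{P'}(g')]=C_{P\otimes P'}([g,g']).$$
Let $P=P_1\otimes\dots\otimes P_k$ be a product of basis projections. Since $I$ is finite and perfect, repeated halving expresses $C_P(g)$, for $g\in I$, with $k^{O(1)}$ gates.

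Take $g\in I$ that exchanges the lines of $q_0$ and $q_1$, and conjugate a diagonal rotation of $Q$ by $C_P(g)$. This performs $e^{itP}$ on the data, up to a phase, and restores $\psi$.

A Hermitian element of $\mathcal A^{\otimes k}$ of norm at most $\pi$ is a real combination of $2^{O(k)}$ such products, with coefficients of size $2^{O(k)}$. By the Trotter formula, any unitary of $\mathcal A^{\otimes k}$ can therefore be performed within $\varepsilon$, up to a phase, at cost polynomial in $2^k$ and $1/\varepsilon$.

**Step 2: clean qubits.** Choose matrix units of $\mathcal A$ that diagonalize $\omega$. Then $\omega$ gives a probability distribution $\mu$ on the diagonal units. Let $\bar\mu$ be obtained by averaging $\mu$ within each simple summand. Since $\omega$ is not a trace, $\mu\ne\bar\mu$.

By Hoeffding's inequality, a frequency test defines a set $\Theta$ of $k$-tuples with
$$\mu^k(\Theta)\ge1-e^{-ck},\qquad\bar\mu^k(\Theta)\le e^{-ck}$$
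for a constant $c>0$.

On each simple summand of $\mathcal A^{\otimes k}$, the distribution $\bar\mu^k$ is uniform and has the same total mass as $\mu^k$. So the summands that are more than half filled by $\Theta$ have total mass at most $2e^{-ck}$. In every other summand, match the tuples of $\Theta$ injectively with tuples outside $\Theta$. This produces $2\times2$ matrix units $e_{ij}\in\mathcal A^{\otimes k}$ with
$$\omega^{\otimes k}(e_{00})\ge1-3e^{-ck}.$$

Take $k=O(\log(N/\varepsilon))$ and use $N$ groups of $k$ blocks. Then $\Omega^{\otimes kN}$ is within $\varepsilon$ of a unit vector in the range of $e_{00}^{\otimes N}$. On $M_2(\mathbb C)^{\otimes N}$, such a vector induces the state $|0^N\rangle$. Each gate of $U$ becomes a unitary of $\mathcal A^{\otimes2k}$.

By Step 1 we obtain, in polynomial time, a pure braid $\gamma$ such that the operator
$$T=(\Omega^{\otimes kN}\otimes1)^*\,\gamma\,(\Omega^{\otimes kN}\otimes1)\in\mathrm{End}(|wb|)$$
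satisfies
$$\|T\psi\|^2=|\langle0^N|U|0^N\rangle|^2+O(\varepsilon).\tag{5}$$

**Step 3: eliminating $\psi$.** Call $S\in\mathrm{End}(|wb|)$ a *process* if it is obtained by adding normalized cups, braiding, and applying normalized caps to neighbouring pairs. Nested cups are obtained from adjacent ones by braiding, so $T$ is a process. Processes are closed under adjoints and composition.

For a process $S$, the number $\mathrm{tr}(S^*S)$ is the probability that all tests succeed in an experiment. To see this, feed $S$ with halves of freshly created pairs, and leave the other halves and the outputs unmeasured.

Let $\mathcal S$ be the real span of the operators $S^*S$, where $S$ is a process. It is a finite-dimensional space of Hermitian operators, so $\mathrm{tr}(AB)$ is positive definite on it. Hence there are fixed processes $S_j$ and real constants $\lambda_j$ such that
$$\langle\psi,A\psi\rangle=\sum_j\lambda_j\,\mathrm{tr}(A\,S_j^*S_j)\qquad(A\in\mathcal S).$$

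Since $T^*T\in\mathcal S$, we conclude that
$$\|T\psi\|^2=\sum_j\lambda_j\,\mathrm{tr}\big((TS_j^*)^*(TS_j^*)\big).$$
The right side is a fixed linear combination of success probabilities of experiments of polynomial size. Estimate them by sampling, and apply (5). ∎

**A consequence for links.** Each probability above equals $J_X(L)/d(X)^{h}$, where $J_X$ is the Reshetikhin–Turaev invariant and $L$ is a framed oriented link diagram with $h$ maxima. So for every anyon without property F, approximating this ratio within a sufficiently small constant is BQP-hard under Turing reductions. This extends the known case of the Jones polynomial [FLW, AA].
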